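\documentclass[a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\disc}{disc}
\newcommand\free{\ensuremath{\mathsf{free}}}
\newcommand\yes{\ensuremath{\mathsf{yes}}}
\newcommand\no{\ensuremath{\mathsf{no}}}

\title{\MakeUppercase{Bounded-dilation embeddings of grids into optimal hypercubes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hypercube networks can run computations that were designed for grids. For this purpose each grid point is given its own vertex of the hypercube, and the quality of the assignment is measured by its dilation: the largest distance between the images of two neighbouring grid points. Gray codes give dilation 1 if the hypercube may be wastefully large. What can be achieved in the optimal hypercube, the smallest one that has enough vertices? For two-dimensional grids the answer is 2, but the general bounds obtained for $d$-dimensional grids since the late 1980s all grow linearly with $d$. In this paper we show that no growth is necessary: every grid embeds into its optimal hypercube with dilation at most 230, whatever its dimension and side lengths. More generally, changing one coordinate by $\delta$ changes at most $230+\lceil\log_2\delta\rceil$ bits, which is optimal up to the additive constant. In particular, $d$ ternary digits can be stored in $\lceil d\log_2 3\rceil$ bits in such a way that changing a digit always flips a bounded number of bits.
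\end{abstract}

\tableofcontents

\clearpage

\section{Introduction}\label{sec:intro}

\subsection{Grids, hypercubes and dilation}

A $d$-dimensional \emph{grid} with side lengths $\ell_1,\ldots,\ell_d$ is the Cartesian product of paths with $\ell_1,\ldots,\ell_d$ vertices. The \emph{hypercube} $Q_n$ is the grid $\{0,1\}^n$. An \emph{embedding} of a graph $G$ into $Q_n$ is an injective map of the vertices, and its \emph{dilation} is the largest Hamming distance between the images of two adjacent vertices of $G$. Embeddings are the standard way to let one parallel network simulate another: a message that crosses one edge of $G$ has to cross at most as many edges of $Q_n$ as the dilation~\cite{Leighton}. To avoid idle processors, one wants to use the \emph{optimal hypercube} of $G$, which has dimension $n=\lceil\log_2|G|\rceil$.

The obvious way to embed a grid is to write each coordinate in a Gray code. This gives dilation 1, but it takes $\sum_i\lceil\log_2\ell_i\rceil$ bits, and no embedding of dilation 1 takes fewer~\cite{Leighton}. Thus almost one bit per coordinate may be lost, and the hypercube may be exponentially larger than the grid. To reach the optimal hypercube, the fractions of bits that are left over by different coordinates must be pooled.

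Livingston and Stout~\cite{LS} asked what this costs in two dimensions. Chan~\cite{Chan} showed that dilation 2 suffices there, and that dilation $4d+1$ suffices in $d$ dimensions; a bound of $4d-1$ was found independently (see~\cite{MPS}). For $d=3$, dilation 5 is possible~\cite{CCCM}. Bettayeb, Miller and Sudborough~\cite{BMS} obtained dilation $d$ under restrictive conditions on the side lengths, and a bound of $2d-1$ was announced in an extended abstract~\cite{BMPS}. The latest general result that we know of is by Miller, Pritikin and Sudborough~\cite{MPS}, who achieve dilation $3d$ if all sides have length at least $2^{22}$. All of these bounds charge a few bit flips for every dimension. They leave open the basic question whether the dilation has to grow with $d$ at all.

The same question arises when one stores an array of symbols in binary memory. Dodis, P\u{a}tra\c{s}cu and Thorup~\cite{DPT} showed how to store $d$ ternary digits in $\lceil d\log_2 3\rceil$ bits such that an update rewrites a constant number of machine words, that is, $O(\log d)$ bits. With so little space it is impossible to \emph{read} each digit from a constant number of bits~\cite{Viola}, but this does not tell us how many bits must \emph{change}. Montanari and Mossel~\cite{MM} constructed compressors for certain random sources under which only a constant number of bits change; their setting allows a small probability of error and is concerned with the asymptotic rate.

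\subsection{Our results}

We answer the question: \emph{every grid embeds into its optimal hypercube with dilation at most 230} (Theorem~\ref{thm:main}). There are no conditions on the dimension, on the side lengths, or on how tightly the grid fits. Under our embedding, a change of $\delta$ in one coordinate flips at most $230+\lceil\log_2\delta\rceil$ bits. As a consequence, tori, arrays over a fixed alphabet, and permutations under adjacent swaps also embed into their optimal hypercubes with bounded dilation. We have not tried to optimize the constant, and for small $d$ the earlier bounds remain better.

One ingredient, a property of the Gray code, comes from work by Bos and Haverkort~\cite{BH} on a different subject, the bounding boxes of sections of Hilbert curves. They build curves by \emph{inflation}, replacing each vertex by a child curve, and they fold the children such that any short section stays in a small subcube, even where it passes from one child to the next. This is why their bounds do not deteriorate with the dimension. We view a curve as a route along which rounding errors can be passed on at the price of a few bit flips, and we use routes of this kind on two scales. Within a single coordinate we use the Gray code, which has the property they call hyperorthogonality (Lemma~\ref{lem:gray}). Across many coordinates we use a curve that is tailored to our problem and, like theirs, built by inflation (Lemma~\ref{lem:curve}).

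Other ingredients have precedents too. Passing a small number from one block of a code to the next is the spill-over technique of P\u{a}tra\c{s}cu~\cite{Patrascu,DPT}, and decoding in the opposite direction is familiar from asymmetric numeral systems~\cite{Duda}. Cutting a sequence at markers is a standard device in finitary coding~\cite{KS}, and realizing an exact probability by reading more and more digits is in the spirit of Knuth and Yao~\cite{KY}. Rounding of partial sums already appears in earlier grid embeddings~\cite{Chan,MPS}.

Section~\ref{sec:notation} fixes our notation. In Section~\ref{sec:rescaling} we describe a simple map from the grid to its optimal hypercube that has small dilation but is not injective. The rest of the construction repairs it. Section~\ref{sec:cuts} cuts the coordinates of each grid point into blocks, in such a way that one change affects at most two blocks. Section~\ref{sec:tails} organizes the possible contents of a block in a weighted tree and threads a curve through each of its levels. In Section~\ref{sec:construction} we use these curves to make the map injective by altering at most 50 bits per block. Section~\ref{sec:evaluation} contains consequences, lower bounds and open questions.

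\subsection{Nomenclature and notation}\label{sec:notation}

\paragraph{General notation}
\begin{itemize}
\item We write $[m]$ for $\{0,\ldots,m-1\}$. Logarithms have base 2.
\item The grid is $G=[\ell_1]\times\cdots\times[\ell_d]$, and $n=\lceil\log|G|\rceil$.
\item The Hamming distance is denoted by $\ham$.
\end{itemize}

\paragraph{Discrepancy}
\begin{itemize}
\item The \emph{total} of a function $c:[A]\to\mathbb{R}$ is the sum of its values. Its \emph{discrepancy} is
\[\disc(c)=\max_{a\in\{0,\ldots,A\}}\Big|\sum_{a'<a}c(a')-\frac aA\sum_{a'<A}c(a')\Big|.\]
\item Discrepancy is a seminorm. For a non-negative function it is at most the total.
\item The discrepancy of a set $S\subseteq[A]$ is that of its indicator function $1_S$.
\end{itemize}

\paragraph{Even subsets}
\begin{itemize}
\item For $S=\{s_0<\cdots<s_{m-1}\}\subseteq[A]$ and $0\le m'\le m$, the \emph{even subset} of $S$ of size $m'$ is $\{s_{\lfloor tm/m'\rfloor}: t\in[m']\}$.
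\item It contains exactly $\lceil lm'/m\rceil$ of the $l$ smallest elements of $S$. Hence its discrepancy is at most $\disc(S)+1$.
\end{itemize}

\section{Rescaled grids}\label{sec:rescaling}

\subsection{Short sections of Gray codes}

The \emph{binary reflected Gray code} is the bijection $g:[2^m]\to\{0,1\}^m$ in which $g(0)$ is zero, and $g(b)$ is obtained from $g(b-1)$ by flipping bit number $z$, where $2^z$ is the largest power of two that divides~$b$. We need the following well-known property, which is the model for the hyperorthogonal curves of~\cite{BH}.

\begin{lemma}\label{lem:gray}
If $|b-b'|\le 2^h$ for an integer $h\ge0$, then $\ham(g(b),g(b'))\le h+1$.
\end{lemma}
\begin{proof}
Among $2^h$ consecutive integers, only one is divisible by $2^h$. So all steps between $b$ and $b'$, with at most one exception, flip one of the bits $0,\ldots,h-1$.
\end{proof}

\subsection{Words, strings and rescaling}

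We first get rid of short sides. We go through the coordinates of $G$ in order and collect them in groups, closing a group as soon as the product of its side lengths reaches $2^{21}$. The remaining coordinates, possibly none, form a last group. Let $N$ be the number of groups, and let $A_j$ be the product of the side lengths in group $j$, so that $A_j\ge2^{21}$ for $j<N$. If $N=1$, then $n\le21$ and any injection will serve. From now on we assume $N\ge2$.

We read the coordinates in group $j$ as a mixed-radix number $x_j\in[A_j]$, with the last coordinate as the most significant digit. Thus a grid point becomes a \emph{word} $x=x_1\ldots x_N$, with \emph{letter} $x_j$ in \emph{position} $j$. All place values are less than $2^{21}$, so changing one coordinate by $\delta$ changes one letter by at most $2^{21}\delta$.

Next we divide the $n$ bits over the positions. Let $Y_0=1$ and $r_0=1$, and for $j\ge1$ let $Y_j$ be the power of two for which $r_j=A_1\cdots A_j/Y_j$ satisfies
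\[64<r_j\le128\quad(1\le j<N),\qquad\qquad \tfrac12<r_N\le1.\]
Then $Y_N=2^n$. Put $B_j=Y_j/Y_{j-1}$, so that
\begin{equation}\label{eq:AB}
A_jr_{j-1}=B_jr_j.
\end{equation}
It follows that each $B_j$ is a power of two with $1<B_j<256A_j$, and that $2^{20}<B_j<2A_j$ for $1<j<N$.

A \emph{string} on positions $j+1,\ldots,i$ is an element of $[B_{j+1}]\times\cdots\times[B_i]$. We identify a string with the concatenation of the Gray codes of its letters, and we measure Hamming distances between strings accordingly. The strings on positions $1,\ldots,N$ are then the vertices of $Q_n$.

\begin{definition}
The \emph{rescaling} in position $j$ is $\phi_j(a)=\lfloor aB_j/A_j\rfloor$. For a word or a contiguous part of a word, $\phi$ denotes the string obtained by rescaling each letter.
\end{definition}

\begin{lemma}\label{lem:phi}
If the grid points $x$ and $x'$ differ in only one coordinate, by $\delta\ge1$, then we have $\ham(\phi(x),\phi(x'))\le30+\lceil\log\delta\rceil$.
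\end{lemma}
\begin{proof}
The two strings differ in at most one letter, by at most $256\cdot2^{21}\delta=2^{29}\delta$. Now apply Lemma~\ref{lem:gray}.
\end{proof}

\section{Cuts}\label{sec:cuts}

\subsection{The challenge}

The map $\phi$ is not injective, since $B_j<A_j$ in some positions. Other positions have room to spare, but if we shift the surplus from each position to the next, a single change may travel through the whole word. We will therefore cut each word into blocks and repair $\phi$ block by block. Each cut has one of a bounded number of \emph{types}. The type is recorded in the block to the right of the cut, and it selects the code that is used for the block to the left. A decoder can then work from right to left.

Suppose the decoder arrives at a cut after position $j$ and knows its type. The part of the string that remains to be read has $Y_j$ possible values, so at most $Y_j$ prefixes $x_1\ldots x_j$ may end with a cut of this type. If there are fewer, strings are wasted, which we cannot afford when the grid almost fills the hypercube. So we want a fraction of \emph{exactly} $1/r_j$ of all prefixes to end with a cut of each type. In general this fraction has an enormous denominator, and the decision to cut must sometimes depend on letters far to the left. The difficulty is to arrange this while no letter ever influences more than two decisions at once.

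\subsection{Markers, starters, relays and deciders}

For $1\le j<N$ we define
\[K_j=\lfloor r_j\rfloor-5\le123,\qquad \beta_j=r_j-K_j\in[5,6),\qquad V_j=\{v: 2\le v\le3,\ vY_j\in\mathbb{Z}\}.\]
The \emph{types} in position $j$ are the elements of $[K_j]$, and we call the elements of $V_j$ \emph{amounts}. We also put $K_0=K_N=1$ and $\beta_0=0$. Let $T_1=\emptyset$, and let $T_j=[128]$ for $1<j<N$.

\begin{lemma}\label{lem:division}
For $1\le j<N$ and $v\in V_j\cup\{1\}$, there are an integer $q_j(v)\ge0$ and amounts $s_{j,t}(v)\in V_{j-1}$, for $t\in T_j$, such that
\begin{equation}\label{eq:division}
B_jv=q_j(v)\,r_{j-1}+R_j(v),\qquad\text{where }R_j(v)=\sum_{t\in T_j}s_{j,t}(v)\le384.
\end{equation}
\end{lemma}
\begin{proof}
For $j=1$ take $q_1(v)=B_1v$, which is an integer because $B_1=Y_1$. For $j>1$ take $q_j(v)=\lfloor(B_jv-256)/r_{j-1}\rfloor$. The remainder lies between 256 and 384, and it is a multiple of $1/Y_{j-1}$, since both $B_jv$ and $r_{j-1}$ are. Any such number is a sum of 128 elements of $V_{j-1}$.
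\end{proof}

We fix one such decomposition for every $j$ and $v$. Let $u_j=A_j-K_jq_j(1)$. From \eqref{eq:AB} and \eqref{eq:division} we get
\begin{equation}\label{eq:u}
u_jr_{j-1}=B_j\beta_j+K_jR_j(1).
\end{equation}
In particular $u_j\ge5B_j/r_{j-1}$. For $j>1$ we have $2B_j/r_{j-1}>2^{14}>128(K_j+1)$. Therefore, for all $1\le j<N$ and $v\in V_j$,
\begin{equation}\label{eq:room}
u_j-(K_j+1)|T_j|\ \ge\ 3B_j/r_{j-1}\ \ge\ q_j(v).
\end{equation}
This leaves enough room for the following classification.

\begin{definition}\label{def:letters}
For $1\le j<N$, let $U_j$ be the even subset of $[A_j]$ of size $u_j$. The letters in position $j$ are of four kinds.
\begin{itemize}
\item The letters outside $U_j$ are \emph{markers}. In increasing order, they receive the types $0,\ldots,K_j-1$ cyclically, so that there are $q_j(1)$ markers of each type.
\item The set $D_j$ of \emph{deciders} is $U_1$ if $j=1$. For $j>1$ it is the even subset of $U_j\setminus\{\min U_j,\max U_j\}$ of size $u_j-128(K_j+1)$. For $v\in V_j$, we denote by $D_j(v)$ the even subset of $D_j$ of size $q_j(v)$.
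\item The other letters of $U_j$ are named \emph{relay $t$}, one for each $t\in T_j$, and \emph{starter $(\sigma,t)$}, one for each $\sigma\in[K_j]$ and $t\in T_j$. For $j>1$ we make sure that $\min U_j$ and $\max U_j$ are relays.
\end{itemize}
\end{definition}

Note that position 1 has no relays or starters. Letters in position $N$ belong to none of the four kinds.

\begin{lemma}\label{lem:spread}
For $1\le j<N$ we have $\disc(U_j)\le1$ and $\disc(D_j(v))\le5$, and the markers of any one type have discrepancy at most 2. For $1<j<N$, the sets $\{\phi_j(a),\ldots,\phi_j(a)+5\}$ with $a\in U_j$ are disjoint subsets of $[B_j]$.
\end{lemma}
\begin{proof}
Taking an even subset, or removing a single element, adds at most 1 to the discrepancy. This gives the first two bounds. The set of all markers has the same discrepancy as $U_j$, and among the first $l$ markers, each type occurs $l/K_j$ times up to an error of 1. This gives the third bound.

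For $1<j<N$, Equation~\eqref{eq:u} yields $u_j\le(6B_j+123\cdot384)/64\le B_j/8$. Consecutive elements of $U_j\cup\{A_j\}$ differ by more than $A_j/u_j-1$. After multiplication by $B_j/A_j$ they differ by more than $B_j/u_j-B_j/A_j>6$, and after rounding down, by at least 6. Since $\phi_j(A_j)=B_j$, the last claim follows.
\end{proof}

\subsection{Definition and stability of cuts}

A marker always causes a cut. A starter asks the letters to its left for permission. Relays pass the request on, and the first letter that is not a relay settles it.

\begin{definition}\label{def:cuts}
Let $x$ be a word and $1\le j<N$. The prefix $x_1\ldots x_j$ \emph{grants} the amount $v\in V_j$ if
\begin{itemize}
\item $x_j\in D_j(v)$, or
\item $x_j$ is relay $t$, and $x_1\ldots x_{j-1}$ grants $s_{j,t}(v)$.
\end{itemize}
The word $x$ has a \emph{cut of type $\sigma$ at $j$} if
\begin{itemize}
\item $x_j$ is a marker of type $\sigma$, or
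\item $x_j$ is starter $(\sigma,t)$, and $x_1\ldots x_{j-1}$ grants $s_{j,t}(1)$.
\end{itemize}
In addition, every word has cuts of type 0 at $0$ and at $N$. If $j<i$ are consecutive cuts, then $x_{j+1}\ldots x_i$ is a \emph{block} of $x$.
\end{definition}

Multiplying \eqref{eq:division} by $Y_{j-1}$ shows, by induction, that exactly $vY_j$ prefixes of length $j$ grant $v$, and that exactly $Y_j$ of them end with a cut of any given type. This is the count we were aiming for. The next lemma shows that the long-distance requests do no harm.

\begin{lemma}\label{lem:stable}
Let $x$ and $x'$ be words that differ only in position $j$. Then they have common cuts $p<j\le p'$ with the following properties. At positions up to $p$ and from $p'$ on, both words have the same cuts, with the same types. Strictly between $p$ and $p'$, each word has at most one cut.
\end{lemma}
\begin{proof}
The presence and type of a cut at a position $i\ne j$ can depend on $x_j$ only if $i>j$, the letter $x_i$ is a starter, and $x_{j+1},\ldots,x_{i-1}$ are all relays. There is at most one such $i$. Let $J$ consist of $j$, if $j<N$, and of this $i$, if it exists. Outside $J$, both words have the same cuts with the same types.

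Let $p$ be the last cut before $j$, and let $p'$ be the first cut that is at least $j$ and not in $J$. There are no cuts at relays, so $p'$ exceeds all elements of $J$. All cuts strictly between $p$ and $p'$ lie in $J$. Finally, suppose $J=\{j,i\}$ and one of the words has a cut at $j$. Then it has a marker or a starter in position $j$. So its prefix of length $j$ grants nothing, and neither does any extension of that prefix by relays. Hence this word has no cut at $i$.
\end{proof}

\section{Tails}\label{sec:tails}

Throughout this section we fix a position $i\in\{1,\ldots,N\}$ and a type $\sigma\in[K_i]$. We study the blocks that can end with a cut of type $\sigma$ at $i$.

\subsection{Definition and weights}

We read such a block from right to left. What we have read at any moment is a \emph{tail}. Its \emph{state} records whether a request is still pending, and if so, whether it must be granted or refused.

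\begin{definition}\label{def:tails}
The only tail on \emph{level} $i$ is the empty sequence, called the \emph{root}. The tails on level $j-1\geq 0$ are the \emph{children} of the tails on level $j$. The children of $w$ are the sequences $aw$ listed in the following table, where $a$ is a letter in position $j$.
\begin{center}\upshape\def\arraystretch{1.2}
\begin{tabular}{|l|l|l|}\hline
state of $w$ & letter $a$ & state of $aw$\\\hline\hline
root, $i=N$ & any letter & $\free$\\\hline
root, $i<N$ & marker of type $\sigma$ & $\free$\\
 & starter $(\sigma,t)$ & $\yes(s_{j,t}(1))$\\\hline
$\free$ & decider or relay & $\free$\\
 & starter $(\tau,t)$, any $\tau$ & $\no(s_{j,t}(1))$\\\hline
$\yes(v)$ & decider in $D_j(v)$ & $\free$\\
 & relay $t$ & $\yes(s_{j,t}(v))$\\\hline
$\no(v)$ & decider not in $D_j(v)$ & $\free$\\
 & relay $t$ & $\no(s_{j,t}(v))$\\
 & starter $(\tau,t)$, any $\tau$ & $\no(s_{j,t}(1))$\\\hline
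\end{tabular}
\end{center}
\end{definition}

A tail on level $j$ occupies positions $j+1,\ldots,i$. All tails on level 0 are $\free$.

\begin{lemma}\label{lem:blocks}
If a word $x$ has consecutive cuts $j<i$, and the cut at $i$ has type $\sigma$, then $x_{j+1}\ldots x_i$ is a tail whose state is $\free$ or of the form $\no(v)$.
\end{lemma}
\begin{proof}
We claim, for $l=i-1$ down to $j$, that $x_{l+1}\ldots x_i$ is a tail, that $x_1\ldots x_l$ grants $v$ if its state is $\yes(v)$, and that $x_1\ldots x_l$ does not grant $v$ if its state is $\no(v)$.

For $l=i-1$ this is the definition of the cut at $i$. Suppose the claim holds for some $l>j$. There is no cut at $l$, so $x_l$ is a decider, a relay, or a starter whose request is refused. These are the options listed for $\free$. By Definition~\ref{def:cuts}, the options under which $x_1\ldots x_l$ grants $v$ are those listed for $\yes(v)$, and the others are those listed for $\no(v)$. So the claim holds for $l-1$.

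If $j=0$, the block is $\free$. Otherwise $x_j$ is a marker or a starter, so $x_1\ldots x_j$ grants nothing and the state cannot be $\yes(v)$.
\end{proof}

We give each tail $w$ on level $j$ two numbers. The first, $\kappa(w)$, is the number of codewords that it will receive: if $w$ can be a block, it needs one for each type of the cut at $j$. The second, its \emph{weight} $\nu(w)$, is the fractional number of strings that must be set aside for its descendants.
\begin{center}\def\arraystretch{1.2}
\begin{tabular}{|c|ccccc|}\hline
 & root, $i=N$ & root, $i<N$ & $\free$ & $\yes(v)$ & $\no(v)$\\\hline
$\kappa(w)$ & 0 & 0 & $K_j$ & 0 & $K_j$\\
$\nu(w)$ & $r_N$ & 1 & $\beta_j$ & $v$ & $\beta_j-v$\\\hline
\end{tabular}
\end{center}

\begin{observation}\label{obs:weights}
The root has weight in $(\frac12,1]$, tails on levels $1,\ldots,i-1$ have weight in $[2,6)$, and tails on level 0 have weight 0.
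\end{observation}

For a tail $w$ on level $j\ge1$, define $c_w:[A_j]\to\mathbb{R}$ by $c_w(a)=\kappa(aw)+\nu(aw)$ if $aw$ is a child of $w$, and $c_w(a)=0$ otherwise. Thus a child in state $\free$, $\yes(v)$ or $\no(v)$ contributes $r_{j-1}$, $v$ or $r_{j-1}-v$, respectively. In each case this is at most 128.

\begin{lemma}\label{lem:balance}
For a tail $w$ on level $j\ge1$, the total of $c_w$ is $B_j\nu(w)$. Moreover, for all $a\in[A_j]$,
\[\Big|\sum_{a'<a}c_w(a')-\nu(w)\phi_j(a)\Big|\le\begin{cases}650&\text{if $w$ is the root,}\\49000&\text{otherwise.}\end{cases}\]
\end{lemma}
\begin{proof}
We compute the total and bound the discrepancy for each state, using Lemma~\ref{lem:spread}.
\begin{itemize}
\item Root, $i=N$. The function $c_w$ is the constant $r_{N-1}$. Its total is $B_Nr_N$ by \eqref{eq:AB}, and its discrepancy is 0.
\item Root, $i<N$. The function is $r_{j-1}$ times the indicator of the markers of type $\sigma$, plus a non-negative function with total $R_j(1)$. Its total is $B_j$ by \eqref{eq:division}, and its discrepancy is at most $2\cdot128+384=640$.
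\item State $\free$. The function is $r_{j-1}1_{U_j}$, minus a non-negative function with total $K_jR_j(1)$. Its total is $B_j\beta_j$ by \eqref{eq:u}, and its discrepancy is at most $128+123\cdot384=47360$.
\item State $\yes(v)$. The function is $r_{j-1}1_{D_j(v)}$, plus a non-negative function with total $R_j(v)$. Its total is $B_jv$ by \eqref{eq:division}, and its discrepancy is at most $5\cdot128+384=1024$.
\item State $\no(v)$. The function is that for $\free$ minus that for $\yes(v)$. Its total is $B_j(\beta_j-v)$, and its discrepancy is at most $48384$.
\end{itemize}
So the partial sum in the lemma differs from $\nu(w)\,aB_j/A_j$ by at most 640 at the root and by at most 48384 elsewhere. Replacing $aB_j/A_j$ by $\phi_j(a)$ adds an error of less than $\nu(w)<6$.
\end{proof}

\subsection{Folded curves through the tails}

The weights are not integers. We will round them and pass the rounding errors on along a curve that visits all tails of a level. These curves are constructed by inflation.

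\begin{definition}\label{def:curve}
The \emph{curve} on level $i$ consists of the root. If the curve on level $j\ge1$ is $w_1,w_2,\ldots$, then the curve on level $j-1$ is obtained by replacing each $w_l$ by its children, in order of increasing first letter if $l$ is odd, and in order of decreasing first letter if $l$ is even.
\end{definition}

The point of making $\min U_j$ and $\max U_j$ relays was to let the ends of successive child curves match, whatever the states of their parents. In the terminology of Li and Sawada~\cite{LiSawada}, it makes the language of tails reflectable.

\begin{lemma}\label{lem:curve}
If $w$ and $w'$ are consecutive on the curve on a level $j\ge1$, then $\ham(\phi(w),\phi(w'))\le17$.
\end{lemma}
\begin{proof}
We use induction on decreasing $j$. For $j=i$ there is nothing to prove.

First suppose that $w$ and $w'$ are children of the same tail $z$, with first letters $a<a'$. No child of $z$ has its first letter between $a$ and $a'$. Applying Lemma~\ref{lem:balance} to both letters, we find that $\nu(z)\big(\phi_{j+1}(a')-\phi_{j+1}(a)\big)$ is at most $128+2\cdot650$ if $z$ is the root, and at most $128+2\cdot49000$ otherwise. By Observation~\ref{obs:weights}, $\phi_{j+1}(a')-\phi_{j+1}(a)<2^{16}$ in both cases, and Lemma~\ref{lem:gray} applies.

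Now suppose that the parents differ. Then $1<j+1<i$. Every tail on level $j+1$ has all relays among the first letters of its children, and no letters outside $U_{j+1}$. So every child curve runs from $\min U_{j+1}$ to $\max U_{j+1}$ or back. It follows that $w$ and $w'$ have consecutive parents and the same first letter, and the induction hypothesis applies.
\end{proof}

\section{Construction of the embedding}\label{sec:construction}

\subsection{Codes that stay close to the rescaling}

\begin{theorem}\label{thm:code}
Fix $i$ and $\sigma$ as in Section~\ref{sec:tails}. One can give each tail $w$ a list of $\kappa(w)$ \emph{codewords}, which are strings on the same positions as $w$, such that:
\begin{enumerate}
\item all codewords of all tails are different, and none is a suffix of another;
\item every codeword of $w$ has Hamming distance at most 50 from $\phi(w)$.
\end{enumerate}
\end{theorem}

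\begin{proof}
\textit{Rounding.}
Let $w_1,w_2,\ldots$ be the curve on level $j$. Put $S_0=0$, $S_l=\nu(w_1)+\cdots+\nu(w_l)$, and
\[m(w_l)=\lceil S_l\rceil-\lceil S_{l-1}\rceil.\]
By Observation~\ref{obs:weights}, we have $m=1$ at the root, $2\le m\le6$ on levels $1,\ldots,i-1$, and $m=0$ on level 0. Over any contiguous section of a curve, the sums of $m$ and of $\nu$ differ by less than 1.

Besides its codewords, each tail $w$ will receive $m(w)$ strings that we call its \emph{stems}. If it has any, one of them is its \emph{main stem}. The stem of the root is the empty string. We proceed level by level, such that all stems and codewords on one level are different, and each of them is obtained by putting one letter in front of a stem of the previous level. Then every proper suffix of a codeword is a stem, and Property~1 follows.

For $j\ge1$, the children of $w_1,\ldots,w_l$ form an initial section of the curve on level $j-1$. Since the numbers $\kappa$ are integers, Lemma~\ref{lem:balance} shows that these children need $\lceil B_jS_l\rceil$ stems and codewords in all. So the children of $w_l$ need exactly
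\begin{equation}\label{eq:need}
M_l=\lceil B_jS_l\rceil-\lceil B_jS_{l-1}\rceil
\end{equation}
strings. Note that $|M_l-B_j\nu(w_l)|<1$.

\medskip
\textit{The children of the root.}
Let $\nu$ be the weight of the root. Its children need $M_1=\lceil B_i\nu\rceil\le B_i$ strings of one letter. We take the even subset of $[B_i]$ of this size, and hand out its elements in increasing order to the children in increasing order. Each child divides its share arbitrarily into stems and codewords.

Suppose the child $a$ receives $b$. The number of elements handed out before $b$ is $\lceil bM_1/B_i\rceil$, which is within 2 of $\nu b$. No child receives more than $6+123$ elements, so by Lemma~\ref{lem:balance} the same number is within $650+1+129$ of $\nu\phi_i(a)$. As $\nu>\frac12$, we get
\begin{equation}\label{eq:last}
|b-\phi_i(a)|\le2\cdot782<2^{11}.
\end{equation}
By Lemma~\ref{lem:gray}, this proves Property~2 on level $i-1$.

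\medskip
\textit{The general step.}
Let $1\le j<i$, suppose that level $j$ has been dealt with, and write $B=B_j$. We give each $w_l$ a \emph{pool} of strings from which its children will be served. Initially it consists of all strings $by$, where $b\in[B]$ and $y$ is a stem of $w_l$. The first $l$ pools together then have a surplus of
\[e_l=B\lceil S_l\rceil-\lceil BS_l\rceil\in[B].\]
For each $l\ge 1$ we choose a stem $z$ of $w_l$ other than the main stem, and we move the strings $bz$, for $b$ in the even subset of $[B]$ of size $e_l$, to the pool of $w_{l+1}$. If $w_l$ is last on the curve, we discard these strings instead. The pools are still disjoint, and the pool of $w_l$ now has exactly $Bm(w_l)-e_l+e_{l-1}=M_l$ strings.

Fix $w=w_l$, and let $y^*$ be its main stem. For each child $aw$ we take as stems the strings
\[(\phi_j(a)+h)\,y^*,\qquad h\in[m(aw)],\]
where $h=0$ gives the main stem. If $j=1$ there are no such strings. If $j>1$ we have $a\in U_j$, so by Lemma~\ref{lem:spread} they belong to the pool of $w$ and their first letters are all different. We sort the rest of the pool by first letter, and hand it out in that order as codewords to the children $aw$, in order of increasing $a$. By \eqref{eq:need} the numbers match.

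\medskip
\textit{The first letter of a codeword.}
Let $P(b)$ be the number of strings in the pool of $w$ whose first letter is less than $b$. Then $P(b)=m(w)b-\lceil be_l/B\rceil+\lceil be_{l-1}/B\rceil$. This is within 1 of $bM_l/B$, and hence
\begin{equation}\label{eq:pool}
|P(b)-\nu(w)b|\le2\qquad(0\le b\le B).
\end{equation}
Let $F(b)$ be the number of codewords among these $P(b)$ strings. Each first letter is used by at most one stem in the pool, and $\nu(w)\ge2$. So \eqref{eq:pool} gives
\begin{equation}\label{eq:dense}
F(b')-F(b)\ge b'-b-4\qquad(0\le b\le b'\le B).
\end{equation}
Consider a child $aw$. The stems in the pool with first letter less than $\phi_j(a)$ are precisely those of the children $a'w$ with $a'<a$. Summing over these children, which form a contiguous section of their curve, we obtain
\[F(\phi_j(a))-\sum\kappa(a'w)=\Big(P(\phi_j(a))-\sum c_w(a')\Big)+\sum\big(\nu(a'w)-m(a'w)\big).\]
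By \eqref{eq:pool} and Lemma~\ref{lem:balance}, the right-hand side has absolute value at most $2+49000+1$.

Now let $by$ be a codeword of $aw$, and let $\rho$ be the number of codewords that were handed out from this pool before it. Then $F(b)\le\rho<F(b+1)$. We also have $0\le\rho-\sum\kappa(a'w)<123$, and therefore $|\rho-F(\phi_j(a))|<50000$. If $b\ge\phi_j(a)$, we apply \eqref{eq:dense} to $\phi_j(a)$ and $b$; otherwise we apply it to $b+1$ and $\phi_j(a)$. Either way we find $|b-\phi_j(a)|\le50005<2^{16}$. By Lemma~\ref{lem:gray}, the first letter contributes at most 17 to the distance between $by$ and $\phi(aw)$.

\medskip
\textit{The other letters of a codeword.}
The string $y$ is a stem of a tail $w'\in\{w_{l-1},w_l\}$. New stems are only ever made from the main stem of the parent. Hence, by induction, a main stem agrees with the rescaling of its tail in all positions except $i$, where \eqref{eq:last} applies. Any other stem also satisfies \eqref{eq:last} in position $i$, and deviates in at most one more position, by at most 5. Lemma~\ref{lem:gray} now gives $\ham(y,\phi(w'))\le12+4$, and Lemma~\ref{lem:curve} gives $\ham(\phi(w'),\phi(w))\le17$. Altogether,
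\[\ham(by,\phi(aw))\le17+12+4+17=50.\qedhere\]
\end{proof}

Note that rounding takes place on every level, yet the errors do not add up over the levels. This is because a string that has been passed along a curve always becomes a codeword, and is never extended again.

\subsection{Dilation $\le230$}

\begin{theorem}\label{thm:main}
For every grid $G$ there is an injective map $f:G\to\{0,1\}^n$, with $n=\lceil\log|G|\rceil$, such that
\[\ham(f(x),f(x'))\le230+\lceil\log\delta\rceil\]
whenever $x$ and $x'$ differ in only one coordinate, by $\delta\ge1$. In particular, every grid embeds into its optimal hypercube with dilation at most 230.
\end{theorem}
\begin{proof}
As explained in Section~\ref{sec:rescaling}, we may assume $N\ge2$. For every $i$ and $\sigma$, fix a code $\mathcal{C}_{i,\sigma}$ as in Theorem~\ref{thm:code}.

Let $x_{j+1}\ldots x_i$ be a block of the word $x$, with a cut of type $\tau$ at $j$ and a cut of type $\sigma$ at $i$. By Lemma~\ref{lem:blocks}, the block is a tail that has $K_j$ codewords in $\mathcal{C}_{i,\sigma}$. We number them from zero and replace the block by codeword number $\tau$. Doing this for all blocks gives a string on positions $1,\ldots,N$, which is a vertex $f(x)$ of $Q_n$.

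To see that $f$ is injective, we recover $x$ from $f(x)$. Suppose we know that $x$ has a cut of type $\sigma$ at a position $i>0$, as we do initially for $i=N$. Exactly one codeword of $\mathcal{C}_{i,\sigma}$ is a suffix of the first $i$ letters of $f(x)$: there is one by construction, and there cannot be two by Property~1. This codeword reveals the block that ends at $i$, and the position and type of the preceding cut. We repeat this until we reach position 0.

Finally, let $x$ and $x'$ be as in the theorem, and take $p$ and $p'$ from Lemma~\ref{lem:stable}. Outside positions $p+1,\ldots,p'$, the two words have the same blocks with the same types at both ends, so $f(x)$ and $f(x')$ agree there. Within these positions, each word has at most two blocks. By Property~2, on these positions $f(x)$ differs from $\phi(x)$ in at most 100 bits, and $f(x')$ differs from $\phi(x')$ in at most 100 bits. Lemma~\ref{lem:phi} completes the proof.
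\end{proof}

\section{Evaluation}\label{sec:evaluation}

\subsection{Comparing to earlier embeddings}

Table~\ref{tab:bounds} lists the bounds discussed in the introduction. Theorem~\ref{thm:main} improves on $4d-1$ for $d\ge58$, on $3d$ for $d\ge77$, and on $2d-1$ for $d\ge116$.

\begin{table}[ht]
\centering\def\arraystretch{1.3}
\caption{Dilation of embeddings of $d$-dimensional grids into their optimal hypercubes.}\label{tab:bounds}
\begin{tabular}{l|l|c}\hline
source & grids & dilation\\\hline
Chan~\cite{Chan} & $d=2$ & 2\\
Chan, Chin, Chu and Mak~\cite{CCCM} & $d=3$ & 5\\
Chan~\cite{Chan}; see also~\cite{MPS} & all & $4d+1$; $4d-1$\\
Miller, Pritikin and Sudborough~\cite{MPS} & sides $\ge2^{22}$ & $3d$\\
Bettayeb, Miller, Peng and Sudborough~\cite{BMPS} & (extended abstract) & $2d-1$\\
Bettayeb, Miller and Sudborough~\cite{BMS} & restricted sides & $d$\\
Theorem~\ref{thm:main} & all & 230\\\hline
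\end{tabular}
\end{table}

The theorem also covers graphs that are not grids. Recall that a graph has \emph{bandwidth} at most $b$ if its vertices can be numbered consecutively such that the numbers of adjacent vertices differ by at most $b$.

\begin{corollary}\label{cor:products}\leavevmode
\begin{enumerate}
\item Any Cartesian product of finite graphs of bandwidth at most $b$, where $b\ge1$, embeds into its optimal hypercube with dilation at most $230+\lceil\log b\rceil$. For tori this is at most 231.
\item Arrays of $d$ symbols from an alphabet of size $q\ge2$ can be encoded in $\lceil d\log q\rceil$ bits such that replacing any symbol by any other flips at most $230+\lceil\log q\rceil$ bits.
\item Permutations of $\{1,\ldots,d\}$ can be encoded in $\lceil\log d!\rceil$ bits such that swapping two adjacent entries flips at most 230 bits.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first item, number the vertices of each factor and apply Theorem~\ref{thm:main} with $\delta\le b$. Cycles have bandwidth 2. The second item is the case of complete graphs on $q$ vertices. For the third, record for each value $v$ how many smaller values stand to its right. This is a bijection from the permutations to $[1]\times[2]\times\cdots\times[d]$, and an adjacent swap changes one coordinate by 1.
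\end{proof}

\subsection{Lower bounds}

The grid $[3]^3$ has a vertex of degree 6, while its optimal hypercube is $Q_5$. So the best dilation that can be guaranteed for all grids lies between 2 and 230. For large steps, Theorem~\ref{thm:main} and the second item of Corollary~\ref{cor:products} are optimal up to an additive constant:

\begin{observation}
Under any injective map from $[q]^d$ to its optimal hypercube, where $q\ge2$, some change of a single coordinate flips at least $\log q$ bits.
\end{observation}
\begin{proof}
The image contains more than half of the vertices of $Q_n$, so it contains two opposite vertices. Their preimages are connected by at most $d$ changes of a single coordinate, and one of these flips at least $n/d\ge\log q$ bits.
\end{proof}

One may wonder whether the relays are needed, or whether an embedding could be defined by rules of bounded range. A standard entropy argument shows that it could not.

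\begin{observation}
If every bit of an injective map from $[3]^d$ to its optimal hypercube $Q_n$ depends on at most $t$ coordinates, then $9^t>n/2$.
\end{observation}
\begin{proof}
For a uniformly random grid point, the probability that a given bit is 1 is a multiple of $3^{-t}$, so it differs from $\frac12$ by at least $\varepsilon=3^{-t}/2$. The entropy of the bit is then at most $1-2\varepsilon^2$. By subadditivity of entropy, $n-1<d\log3\le n(1-9^{-t}/2)$.
\end{proof}

Thus some bits must depend on an unbounded number of coordinates, even though no change of a coordinate ever flips more than a bounded number of bits.

\subsection{Questions for further research}

What is the best constant? Much of our 230 pays for crude discrepancy estimates and for the large letters that we use to keep the four kinds apart. We do not know whether dilation 2 suffices for all grids, as it does in two dimensions.

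We have only considered dilation. If all edges of the grid carry messages at the same time, one also cares about the \emph{congestion}, the largest number of routes that share an edge of the hypercube. The embedding of Miller et al.~\cite{MPS} has congestion $O(d)$, and we have not proved a bound for ours. Can dilation and congestion both be bounded by constants?

Finally, our decoder reads from right to left, and we have no bound on the number of coordinates that may change when one bit is flipped. Is there an embedding of $[3]^d$ into its optimal hypercube that preserves all distances up to a constant factor?

\end{document}
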